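\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bx}{\mathbf x}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\gd}{gd}

\begin{document}

\title[The Einstein--Boltzmann system with large data]
{Global renormalized solutions of the spherically symmetric
Einstein--Boltzmann system with large data}
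\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a global existence theorem of DiPerna--Lions type for the
asymptotically flat, spherically symmetric Einstein--Boltzmann system
in Schwarzschild coordinates. The data have finite mass, entropy and
first spatial moment, and satisfy $\sup 2m/r<1$. They may be
arbitrarily large, and matter may occupy the centre. The admissible
collision kernels include hard balls. The field equations hold without
a defect measure, no point mass forms at the centre, and the ADM mass
and the particle number are conserved. Velocity averaging gives
compactness at bounded momenta. The main new step shows that no energy
escapes to infinite momentum. It combines a Povzner inequality in
light-cone variables with an energy-weighted interaction estimate.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

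In general relativity, a gas of colliding particles that move in their
own gravitational field is described by the Einstein--Boltzmann system.
This is a kinetic equation whose drift is heterogeneous and is
determined by the solution itself. The drift is also rough: if only the
energy is controlled, the Christoffel symbols are no better than
integrable.

We study this system in spherical symmetry, with the metric
$$
-e^{2\mu(t,r)}dt^2+e^{2\lambda(t,r)}dr^2+r^2d\Omega^2 .
$$
The particle mass, the speed of light and the gravitational constant
equal one. Define $\sigma$, $c$ and the Hawking mass $m$ by
$$
\sigma=\mu+\lambda,\qquad c=e^{\mu-\lambda},\qquad
e^{-2\lambda}=1-\frac{2m}r .
$$
As in \cite{RR}, the particle density $f(t,\bx,\bp)\ge0$ depends on
$\bx\in\R^3$, with $r=|\bx|$, and on the momentum $\bp\in\R^3$ in an
orthonormal frame. It is invariant under simultaneous rotations of
$\bx$ and $\bp$. We write $p^0=\sqrt{1+|\bp|^2}$, $w=\bx\cdot\bp/r$ and
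$\bp_\perp=\bp-w\bx/r$. The Boltzmann equation is
\begin{equation}\label{eq:B}
\begin{split}
\cT f:={}&\pa_t(e^\lambda f)+\Div_\bx\Bigl(e^\mu\frac{\bp}{p^0}f\Bigr)\\
&-\Div_\bp\Bigl(\bigl(w\,\pa_te^\lambda+p^0\pa_re^\mu\bigr)
\frac{\bx}rf\Bigr)=e^\sigma Q(f).
\end{split}
\end{equation}
Note that $\cT1=0$. In terms of the moments
$$
(\nu,\rho,j,S,S_\perp)=\int_{\R^3}
\Bigl(1,\,p^0,\,w,\,\frac{w^2}{p^0},\,\frac{|\bp_\perp|^2}{p^0}\Bigr)f\,d\bp,
$$
the full set of Einstein equations reads
\begin{align}
\pa_rm&=4\pi r^2\rho,&
\pa_r\sigma&=4\pi re^{2\lambda}(\rho+S),\label{eq:E1}\\
\pa_tm&=-4\pi r^2cj,&
\pa_r(c\,\pa_r\mu)-\pa_t(c^{-1}\pa_t\lambda)&=\cR,\label{eq:E2}
\end{align}
where $\cR=e^\sigma\bigl(4\pi(\rho-S+S_\perp)-2m/r^3\bigr)$. The
boundary conditions are $m(t,0)=0$ and $\sigma(t,\infty)=0$.

For four-momenta $p,q$, put $P=p+q$, $s=-P\cdot P$ and $g=\sqrt{s-4}$,
the signature being $(-,+,+,+)$. After a collision the momenta are
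$$
p'=\tfrac12(P+g\omega),\qquad q'=\tfrac12(P-g\omega),
$$
where $\omega$ lies on the unit sphere of the spacelike hyperplane
$P^\perp$. Let $\av{\cdot}_\omega$ be the uniform average over this
sphere. Then $Q=Q^+-Q^-$, with $Q^-(f)=fL(f)$ and
$$
Q^+(f)=\int_{\R^3}B(g)\av{f(p')f(q')}_\omega\frac{d\bq}{p^0q^0},\qquad
L(f)=\int_{\R^3}B(g)f(q)\frac{d\bq}{p^0q^0}.
$$
We assume that
\begin{equation}\label{ass:B}
B\text{ is continuous and nondecreasing},\qquad 0\le B(g)\le B_0s .
\end{equation}
Hard balls correspond to $B=g\sqrt s$. The initial density $f_0\ge0$ is
spherically symmetric and satisfies
\begin{equation}\label{ass:f}
\int_{\R^6}\bigl(p^0+r+|\log f_0|\bigr)f_0\,d\bx\,d\bp<\infty,\qquad
\sup_{r>0}\frac2r\int_{|\bx|<r}\rho_0\,d\bx<1 .
\end{equation}
The second condition says, in a uniform way, that the initial slice has
no trapped spheres.

In flat space, global solutions for large data were constructed by
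DiPerna and Lions \cite{DL}, using the averaging lemmas of \cite{GLPS}.
The special relativistic case is due to Dudy\'nski and
Ekiel-Je\.zewska \cite{DE}. For the Einstein--Boltzmann system, local
existence goes back to Bancel and Choquet-Bruhat \cite{BC}; see also Lee
and Rendall \cite{LR}. There are global theorems for spatially
homogeneous solutions, for instance \cite{LLN,LN}, and perturbative ones
on prescribed cosmological backgrounds \cite{STV}. In the coordinates
used here, the collisionless system has global solutions for small data
\cite{RR}, and its singularities must start at the centre
\cite{And,RRS}. For a scalar field, Christodoulou \cite{Chr} constructed
global generalized solutions with large data.

Our starting point is the work of Erceg, Karlsen and Mitrovi\'c
\cite{EKM}, who extended G\'erard's averaging theorem \cite{Ger} to
irregular drifts and $L^p$ solutions. They single out the
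DiPerna--Lions theory on curved and rough geometries as an open problem,
with the Einstein--Boltzmann system as a principal example.

We solve this problem for the coupled system
\eqref{eq:B}--\eqref{eq:E2}. Theorem \ref{thm:main} states that, under
\eqref{ass:B} and \eqref{ass:f}, there is a renormalized solution for
all $t\ge0$, and that it conserves the ADM mass. We know of no earlier
global existence theorem for general large asymptotically flat data for
this system.

Velocity averaging is not enough for this purpose. The source in the
Einstein equations contains the energy density, which is the highest
moment that the DiPerna--Lions bounds control. These bounds allow energy
to disappear at $|\bp|=\infty$ along an approximating sequence. In flat
space the price is that energy conservation becomes an inequality. With
gravity, the lost energy would still curve spacetime, and the limit
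would not solve the Einstein equations. Our main task is to exclude this
loss.

For the nonrelativistic equation in one space dimension, Cercignani
\cite{Cer} obtained energy conservation, under restrictions on the
kernel, from the interaction functional of Bony \cite{Bon}. See
\cite{BCP,Zhu} for later work in that setting. We use the same type of
functional. It only detects pairs with different radial velocities,
whereas a relativistic pair with equal radial velocities can exchange a
large amount of energy. The new ingredient is a superlinear moment that
does not increase, on average, in collisions of the latter kind (Lemma
\ref{lem:povzner}). This is an inequality in the tradition of Povzner
\cite{Pov}. Its error term is controlled by a weighted form of Bony's
estimate (Lemma \ref{lem:bony}).

Two other ideas are borrowed. The use of the second-order field equation
to remove the pointwise matter terms from the characteristics comes from
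\cite{And,RRS}; we express it as a change of frame. The passage to the
limit in the collision term follows Lions \cite{Lio}.

Section \ref{sec:disc} discusses the scope of the result. In Section
\ref{sec:main} we state the main theorem and reduce it to the control of
large momenta, which is the subject of Section \ref{sec:tail}. The
appendix constructs the approximate solutions and proves a chain rule.

\section{Scope and discussion}\label{sec:disc}

\subsection{Cross sections}
The differential cross section is a constant multiple of $B/(g\sqrt s)$.
Thus \eqref{ass:B} covers the isotropic cross sections $g^{-a}$ for
$0\le a\le1$, as well as constant $B$. No truncation at small or large
relative momentum is imposed. Isotropy and monotonicity are needed for
our proof of Lemma \ref{lem:povzner}.

\subsection{Gravitational collapse}
Nothing in \eqref{ass:f} prevents collapse. Schwarzschild time slices do
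not enter the trapped region, and we obtain a quantitative form of this
fact: $1-2m/r$ decays at most exponentially in $t$ at each $r>0$. The
metric may become singular at $r=0$. If it does, the solution continues,
and the singularity neither absorbs nor emits mass or particles.

\subsection{What remains open}
We do not prove uniqueness or regularity. In particular, the theorem
does not decide cosmic censorship. The problem without symmetry, and the
case of general anisotropic cross sections, are not treated.

\section{Global renormalized solutions}\label{sec:main}

We first describe the argument. We truncate the collision operator and
place a small Schwarzschild black hole at the centre. Matter does not
reach its horizon in finite time, so this problem has global Lipschitz
solutions and needs no boundary condition for $f$. The field equations
give bounds on the metric and the entropy that do not depend on the size
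of the hole. Once large momenta are controlled, the metrics converge
locally uniformly, and velocity averaging gives strong convergence of
the moments. The limiting force is only integrable. After a radial
boost of the frame, however, the characteristic field has Sobolev
regularity, and this permits renormalization.

\begin{definition}\label{def:sol}
A \emph{global renormalized solution} with datum $f_0$ is a triple
$(f,\lambda,\mu)$ with the following properties.
\begin{enumerate}
\item[(i)] $f\ge0$ is spherically symmetric, $t\mapsto p^0f(t)$ is
weakly continuous from $[0,\infty)$ to $L^1(\R^6)$, and $f(0)=f_0$.
\item[(ii)] $\lambda,\mu$ are continuous on $[0,\infty)\times(0,\infty)$.
Equations \eqref{eq:E1} hold for every $t$, with $m(t,0)=0$ and
$\sigma(t,\infty)=0$. Equations \eqref{eq:E2} hold in
$\mathcal D'((0,\infty)^2)$.
\item[(iii)] The coefficients of $\cT$ and the functions
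$e^\sigma Q^\pm(f)/(1+f)$ belong to $L^1_\loc([0,\infty)\times\R^6)$.
If $\beta\in C^1([0,\infty))$, and $\beta$ and $(1+z)\beta'(z)$ are
bounded, then
$$
\cT\beta(f)=e^\sigma\beta'(f)Q(f)
$$
weakly on $[0,\infty)\times\R^6$, with initial datum $\beta(f_0)$. The
test functions need not vanish at $\bx=0$.
\end{enumerate}
\end{definition}

Integrals written without a differential are taken over $\R^6$ with
respect to $d\bx\,d\bp$.

\begin{theorem}\label{thm:main}
Assume \eqref{ass:B} and \eqref{ass:f}. Then the Einstein--Boltzmann
system has a global renormalized solution with datum $f_0$. For all
$t\ge0$, with $\lambda_0=\lambda(0,\cdot)$,
\begin{gather*}
\int p^0f(t)=\int p^0f_0,\qquad
\int e^\lambda f(t)=\int e^{\lambda_0}f_0,\\
\int e^\lambda f\log f\,(t)\le\int e^{\lambda_0}f_0\log f_0 .
\end{gather*}
There is $d\in(0,1]$, depending only on the supremum in \eqref{ass:f},
such that
\begin{equation}\label{eq:lambda}
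1\le e^{2\lambda(t,r)}\le1+d^{-1}e^{2t/r}.
\end{equation}
\end{theorem}

\begin{remark}
The two conserved quantities are the ADM mass and the particle number.
The sources in \eqref{eq:E1}--\eqref{eq:E2} are the moments of $f$
itself. Hence the local energy law
$\pa_t(r^2\rho)+\pa_r(r^2cj)=0$ holds. The second equation in
\eqref{eq:E2} is the local momentum law in conservation form.
\end{remark}

\subsection{Preliminary considerations}
The field equations imply
\begin{equation}\label{eq:coef}
\begin{gathered}
\pa_t\lambda=-4\pi re^\sigma j,\qquad
c\,\pa_r\mu=e^\sigma\Bigl(\frac m{r^2}+4\pi rS\Bigr),\\
\pa_rc=e^\sigma\Bigl(\frac{2m}{r^2}-4\pi r(\rho-S)\Bigr).
\end{gathered}
\end{equation}
Moreover, $\sigma\le0\le\lambda$, so $c\le1-2m/r$. We also have
$2|j|\le\rho+S$ and $0\le S_\perp\le\rho-S$.

Define the radial velocity $v=w/p^0$. Define the transverse mass $k$, the
rapidity $y$ and the light-cone momenta $p^\pm$ by
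$$
k=\sqrt{1+|\bp_\perp|^2},\qquad p^\pm=p^0\pm w=ke^{\pm y}.
$$
A dot denotes the derivative along the characteristics of $\cT$. The
angular momentum $\ell=r|\bp_\perp|$ is constant on them, and
$$
\dot r=cv,\qquad
\dot y=\frac cr(1-k^{-2})-v\,\pa_t\lambda-c\,\pa_r\mu .
$$
Set
$$
\Theta=\int_r^\infty4\pi\bar re^{2\lambda}j\,d\bar r,\qquad
\kappa=\int_r^\infty\cR\,d\bar r .
$$
Equations \eqref{eq:E2} then become
\begin{equation}\label{eq:frame}
c\,\pa_r\Theta=\pa_t\lambda,\qquad
\pa_t\Theta=\kappa+c\,\pa_r\mu .
\end{equation}
For the boosted rapidity $\vt=y+\Theta$ we obtain
\begin{equation}\label{eq:char}
\dot r=c\tanh(\vt-\Theta),\qquad
\dot\vt=\kappa+\frac cr(1-k^{-2}),\qquad
\frac{\dot k}k=-\frac{cv}r(1-k^{-2}).
\end{equation}

The measure $d\bp\,d\bq/(p^0q^0)$ equals a function of $s$ times
$d^4P\,d\omega_0$, where $\omega_0=(p-q)/g$. Exchanging $\omega$ and
$\omega_0$ gives the usual weak form
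\begin{equation}\label{eq:weak}
\int\psi\,Q(f)\,d\bp=\frac12\int B\av{\Delta\psi}_\omega\,d\mathfrak m,
\qquad d\mathfrak m=f(p)f(q)\frac{d\bp\,d\bq}{p^0q^0},
\end{equation}
where $\Delta\psi=\psi(p')+\psi(q')-\psi(p)-\psi(q)$. Since
$s\le4p^0q^0$, we have $L(f)\le4B_0\nu$.

\subsection{Approximate solutions}
Truncate $f_0$ and mollify it with a sufficiently narrow radial kernel
on $\R^6$. This gives spherically symmetric functions
$0\le f_0^n\in C_c^\infty(\{\bx\ne0\})$ such that
$$
\int(p^0+r)|f_0^n-f_0|+\int|f_0^n\log f_0^n-f_0\log f_0|\to0 .
$$
We can arrange that the supremum in \eqref{ass:f} stays below a fixed
$\Gamma<1$. Fix $d\in(0,1]$ with $\Gamma(1+d)<1$. Choose
$r_n\downarrow0$ so small that $f_0^n=0$ for $r\le2r_n$ and
\begin{equation}\label{eq:m0}
2m_n(0,r):=r_n+2\int_{|\bx|<r}\rho_0^n\,d\bx\le\frac r{1+d}
\qquad\text{for }r\ge(1+d)r_n .
\end{equation}

The functions $B_n(g)=\inf_{\bar g\ge0}(B(\bar g)+n|g-\bar g|)$ are
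Lipschitz, satisfy \eqref{ass:B}, and converge locally uniformly to
$B$. Define $Q_n$, $Q_n^\pm$ and $L_n$ using the kernel
$$
\mathsf B_n=\frac{\min\{1,(n-P^0)_+\}}{1+\nu(t,r)/n}\,B_n(g).
$$
Formula \eqref{eq:weak} remains valid for this kernel.

By Lemma \ref{lem:approx}, the system \eqref{eq:B}--\eqref{eq:E2} with
$Q_n$ in place of $Q$ has a solution $(f_n,\lambda_n,\mu_n)$ for $t\ge0$
and $r>r_n$. On bounded time intervals $f_n$ is Lipschitz and compactly
supported in $\{r>r_n\}$. We have $m_n=r_n/2$ near $r=r_n$, and
$\sigma_n=0$ for large $r$. For $r\le r_n$ we set $f_n=0$ and
$m_n=r_n/2$.

Let
$$
D_n=\int\mathsf B_n\Bigl\langle\bigl(f_n(p')f_n(q')-f_n(p)f_n(q)\bigr)
\log\frac{f_n(p')f_n(q')}{f_n(p)f_n(q)}\Bigr\rangle_\omega
\frac{d\bq}{p^0q^0}\ge0 .
$$
Splitting according to whether the quotient exceeds $A$ gives
\begin{equation}\label{eq:gainloss}
Q_n^+(f_n)\le AQ_n^-(f_n)+\frac{D_n}{\log A},\qquad A>1 .
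\end{equation}
We fix $T>0$. Constants may depend on $T$, $B_0$ and $f_0$, but not on
$n$. We often omit the index $n$.

\begin{lemma}\label{lem:apriori}
The approximate solutions satisfy \eqref{eq:lambda} for
$r\ge r_n(1+de^{-t/r_n})$, and $f_n$ vanishes for smaller $r$.
Furthermore,
\begin{gather}
m(t_1,r-|t_1-t_2|)\le m(t_2,r)\le m(t_1,r+|t_1-t_2|),\label{eq:speed}\\
\int_{r_n}^\infty4\pi re^{\sigma+2\lambda}(\rho+S)\,dr\le1,\label{eq:mor}\\
\int_{r_n}^\infty|\pa_te^\lambda|\,dr\le\frac12,\qquad
\int_{r_n}^\infty|\pa_re^\mu|\,dr\le1,\label{eq:L1}\\
\sup_{t\le T}\int e^\lambda f\bigl(p^0+r+|\log f|\bigr)
+\int_0^T\!\!\int e^\sigma D_n\,dt\le C.\label{eq:entropy}
\end{gather}
\end{lemma}

\begin{proof}
We have $|\pa_tm|\le(1-2m/r)\pa_rm$, which gives \eqref{eq:speed}. For
$a\ge r_n/2$ put $R_a(t)=2a(1+de^{-t/(2a)})$. Then
$R_a'\le-(1-2a/R_a)$, so
$$
\frac d{dt}m(t,R_a(t))\le\frac{2\pa_rm}{R_a}\,(a-m).
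$$
By \eqref{eq:m0}, $m(0,R_a(0))\le a$. Hence $m(t,R_a(t))\le a$ for all
$t$. The choice $a=r_n/2$ gives the assertion about the support. Every
larger radius equals $R_a(t)$ for some $a$ with $2a\ge r/2$. Therefore
$r/(2m)\ge1+de^{-2t/r}$, which is \eqref{eq:lambda}.

The integrand in \eqref{eq:mor} is $\pa_re^\sigma$, and $\sigma\le0$.
This proves \eqref{eq:mor}. The bounds \eqref{eq:L1} follow from
\eqref{eq:coef}, since $2|j|\le\rho+S$ and $\mu\le0$ is increasing in
$r$. Initially $e^{\lambda}\le C+(1-r_n/r)^{-1/2}$, so \eqref{eq:L1}
also gives
\begin{equation}\label{eq:length}
\int_{r_n}^Re^{\lambda(t,r)}\,dr\le CR\qquad(R\ge1,\ t\le T).
\end{equation}

The particle number $\int e^\lambda f$ is conserved, and it bounds the
derivative of $\int e^\lambda rf$. In the balance for the proper energy,
the terms quadratic in $f$ cancel:
$$
\frac d{dt}\int e^\lambda p^0f
=-\int e^\lambda(S\,\pa_t\lambda+cj\,\pa_r\mu)\,d\bx
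=-4\pi\int_{r_n}^\infty e^{\sigma+\lambda}mj\,dr\le\frac14 .
$$
Here we used $m\le r/2$ and \eqref{eq:mor}.

Multiply the equation by $1+\log(f+\eps)$, symmetrize the collision
integral, and let $\eps\downarrow0$. The symmetrized integrand is
bounded below by $-C_n\eps|\log\eps|$ on its bounded support. Fatou's
lemma therefore yields
\begin{equation}\label{eq:H}
\int e^\lambda f\log f\,(t)+\frac14\int_0^t\!\!\int e^\sigma D_n\,dt
\le\int e^{\lambda}f\log f\,(0).
\end{equation}
Finally, $(-f\log f)_+\le af+e^{-a}$ for $a\ge0$. Taking $a=p^0+r$ and
using \eqref{eq:length}, we obtain \eqref{eq:entropy}.
\end{proof}

Since the total mass is bounded, \eqref{eq:lambda} implies, for each
$h>0$ and all large $n$,
\begin{equation}\label{eq:bounded}
|\lambda|+|\mu|+|\Theta|+|\kappa|\le C_h
\qquad\text{on }[0,T]\times[h,\infty).
\end{equation}
For $0<h<1$, let $\zeta_h(r)$ equal $0$ for $r\le h^2$ and $1$ for
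$r\ge h$, and let it be affine in $\log r$ in between. By
\eqref{eq:mor},
\begin{equation}\label{eq:flux}
\int\zeta_h'(r)\,e^\mu p^0f\le\frac1{|\log h|}.
\end{equation}
This bound controls every flux through the centre.

\subsection{Velocity averaging}
In the rest of this section we use Theorem \ref{thm:tail}, whose proof
depends only on the estimates above. We pass to subsequences without
relabelling, and diagonalize in $T$. Put $\beta_\eps(z)=z/(1+\eps z)$.
By \eqref{eq:entropy},
\begin{equation}\label{eq:trunc}
\lim_{\eps\to0}\ \sup_{n,\ t\le T}
\int\bigl(|f_n-\beta_\eps(f_n)|+|f_n-f_n\beta_\eps'(f_n)|\bigr)=0 .
\end{equation}

\begin{lemma}\label{lem:compact}
There is a triple $(f,\lambda,\mu)$ satisfying \emph{(i)} and \emph{(ii)}
of Definition \ref{def:sol} such that the following hold.
\begin{enumerate}
\item[(a)] $p^0f_n(t)\rightharpoonup p^0f(t)$ in $L^1(\R^6)$, uniformly
for $t\le T$.
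\item[(b)] $\lambda_n,\mu_n,\Theta_n,\kappa_n$ converge locally
uniformly for $r>0$ to the corresponding functions of the limit.
\item[(c)] If $\psi(\bx,\bp)$ is rotation invariant, continuous for
$\bx\neq0$, and $|\psi|\le Cp^0$, then
$\int\psi f_n\,d\bp\to\int\psi f\,d\bp$ in $L^1([0,T]\times\R^3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The energy in $\{r<h\}$ is at most $h/2$. By \eqref{eq:speed}, the energy
at large $r$ is uniformly small. Together with Theorem \ref{thm:tail}
and \eqref{eq:entropy}, this shows that $\{p^0f_n(t):n\ge1,\ t\le T\}$
is relatively weakly compact in $L^1$. By \eqref{eq:speed}, the $m_n$
are then equicontinuous. By \eqref{eq:lambda}, the $\lambda_n$ are
locally equicontinuous for $r>0$.

Fix $\eps$ and let $u_n=\beta_\eps(f_n)$. Then
\begin{equation}\label{eq:ren-n}
\cT_nu_n=e^{\sigma_n}\beta_\eps'(f_n)Q_n(f_n).
\end{equation}
We have $\beta_\eps'(f_n)Q_n^-(f_n)\le C_\eps\nu_n$. Hence, by
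\eqref{eq:gainloss} and \eqref{eq:entropy}, both sequences
$\beta'_\eps(f_n)Q_n^\pm(f_n)$ are equi-integrable on compact subsets of
$\{\bx\ne0\}$. Using \eqref{eq:L1}, we see that
$t\mapsto\int e^{\lambda_n}u_n\psi$ is equicontinuous for each
$\psi\in C_c^\infty(\{\bx\ne0\})$. Now \eqref{eq:trunc} and the
Arzel\`a--Ascoli theorem give (a). The integral formulas for $m$,
$\sigma$, $\Theta$ and $\kappa$ give (b). We can therefore pass to the
limit in \eqref{eq:E1} and \eqref{eq:frame}, using \eqref{eq:coef}. This
proves (i) and (ii).

Part (c) is a heterogeneous averaging lemma of the kind proved in
\cite{EKM,Ger}. With one space variable it has a short proof by
compensated compactness \cite{Tar}. Take $\bx=re_1$, and let
$\psi\in C_c^\infty(\R^3)$ be invariant under rotations about $e_1$. The
fields
$$
X_n^\psi(t,r)=r^2\int(e^{\lambda_n},e^{\mu_n}v)\,\psi u_n\,d\bp
$$
are locally bounded. By \eqref{eq:ren-n} and \eqref{eq:L1}, their
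divergences are bounded in $L^1_\loc$. By Murat's lemma, these
divergences are precompact in $H^{-1}_\loc$. The div--curl lemma gives
$$
(X_n^{\psi_1}-X^{\psi_1})\wedge(X_n^{\psi_2}-X^{\psi_2})
\rightharpoonup0,
$$
where $X^\psi$ is the weak limit of $X^\psi_n$.

Let $u$ be the weak-$*$ limit of $u_n$, and let $V(t,r,\bp,\bq)$ be that
of $(u_n-u)(\bp)(u_n-u)(\bq)$. In view of (b), we have shown that
$(v(\bp)-v(\bq))V=0$. Hence $V=0$ almost everywhere, and
$\int\psi(u_n-u)\,d\bp\to0$ in $L^2_\loc$. Now (c) follows from
\eqref{eq:trunc} and the weak compactness established above.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We first work on $\{\bx\ne0\}$. By Lemma \ref{lem:compact} and
\eqref{eq:coef}, the coefficients of $\cT_n$ converge to those of $\cT$
in $L^1_\loc$. We may assume that $f_n\,d\bp\to f\,d\bp$ narrowly for
almost every $(t,\bx)$. Since $B/(p^0q^0)$ is bounded and continuous, we
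get $L_n(f_n)\to L(f)$ in $L^1_\loc$. For the same reason,
\begin{equation}\label{eq:gainav}
\int\psi\,Q_n^+(f_n)\,d\bp\to\int\psi\,Q^+(f)\,d\bp
\quad\text{a.e.},\qquad\psi\in C_c(\R^3).
\end{equation}

Let $\eps$ run through a sequence decreasing to zero. Denote by
$u_\eps$, $z_\eps$ and $G_\eps$ the weak limits, as $n\to\infty$, of
$\beta_\eps(f_n)$, $f_n\beta_\eps'(f_n)$ and
$\beta_\eps'(f_n)Q_n^+(f_n)$. From \eqref{eq:ren-n},
\begin{equation}\label{eq:ueps}
\cT u_\eps=e^\sigma\bigl(G_\eps-z_\eps L(f)\bigr),\qquad
u_\eps|_{t=0}=\beta_\eps(f_0).
\end{equation}
We have $z_\eps\le u_\eps$, and both increase to $f$ by
\eqref{eq:trunc}. Let $D\in L^1$ be the absolutely continuous part of a
weak limit of the measures $e^{\sigma_n}D_n$. Then \eqref{eq:gainloss}
gives
\begin{equation}\label{eq:dom}
e^\sigma G_\eps\le2e^\sigma z_\eps L(f)+D/\log2 .
\end{equation}

We claim that $G_\eps\uparrow Q^+(f)$. By Egorov's theorem, it is enough
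to prove this on $K\times\{|\bp|\le R\}$, where $K$ is a compact set of
points $(t,\bx)$ on which the $\nu_n$ are uniformly bounded. There
$Q_n^-(f_n)\le Cf_n$, so $Q_n^+(f_n)$ is equi-integrable by
\eqref{eq:gainloss}. Its weak limit is $Q^+(f)$ by \eqref{eq:gainav}.
Equi-integrability also shows that
$(1-\beta_\eps'(f_n))Q_n^+(f_n)\to0$ in $L^1$ as $\eps\to0$, uniformly
in $n$. The claim follows.

Let $\beta$ be as in Definition \ref{def:sol}. Lemma \ref{lem:chain},
applied to \eqref{eq:ueps}, yields
$$
\cT\beta(u_\eps)=e^\sigma\beta'(u_\eps)\bigl(G_\eps-z_\eps L(f)\bigr).
$$
By \eqref{eq:dom}, the right side is dominated by $C(\nu+D)$. Letting
$\eps\to0$ gives the renormalized equation on $\{\bx\ne0\}$, with its
initial datum. It also gives $e^\sigma Q^\pm(f)/(1+f)\le C(\nu+D)$.
The bounds \eqref{eq:L1} and \eqref{eq:length} pass to the limit. Thus
all terms are locally integrable up to the centre. Multiply an arbitrary
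test function by $\zeta_h$. The extra term is bounded by
$C\int r^2\zeta_h'\,dr$, which tends to zero with $h$. This proves (iii).

Conservation of $\int p^0f$ and the bound \eqref{eq:lambda} follow from
Lemma \ref{lem:compact}. By \eqref{eq:flux},
$$
\int(1-\zeta_h)e^{\lambda_n}f_n(t)
\le C\int(1-\zeta_h)f_0^n+\frac T{|\log h|}.
$$
So no particles concentrate at the centre, and $\int e^\lambda f$ is
conserved.

Finally, the entropy in a region $h<r<R$ is lower semicontinuous, by
convexity and Lemma \ref{lem:compact}. Outside this region, use
$-f\log f\le af+e^{-a}$ with $a=\eps(p^0+r)$. By \eqref{eq:entropy} and
\eqref{eq:length}, the entropy of $f_n$ there is at least
$-C\eps-C_\eps(h^2+R^{-1})$. In \eqref{eq:H}, let $n\to\infty$, then
$h\to0$ and $R\to\infty$, and then $\eps\to0$. This gives the entropy
inequality. \qed

\section{Energy at large momenta}\label{sec:tail}

\subsection{A Povzner inequality in light-cone variables}
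Let $p$ and $q$ have transverse masses $k,k_*$ and rapidities $y,y_*$.
Let $\varphi$ be the angle between $\bp_\perp$ and $\bq_\perp$. Put
$$
\delta=y-y_*,\qquad K^2=P^+P^-=k^2+k_*^2+2kk_*\cosh\delta .
$$
Then
\begin{equation}\label{eq:s}
s=2+2kk_*\cosh\delta-2|\bp_\perp||\bq_\perp|\cos\varphi
\le4kk_*\cosh\delta .
\end{equation}
We write $\av{\cdot}$ for the average over both $\omega$ and $\varphi$.
By spherical symmetry, $f(t,\bx,\cdot)$ is invariant under rotations
about $\bx$. For axially symmetric $\psi$, we may therefore replace
$B\av{\Delta\psi}_\omega$ by $\av{B\Delta\psi}$ in \eqref{eq:weak}. The
truncation factor in $\mathsf B_n$ depends on neither $\omega$ nor
$\varphi$.

We shall use the two weights
$$
\cW_0=k^2k_*^2\sinh^2\delta,\qquad
\cW_1=(p^0+q^0)\,kk_*\sinh\delta\tanh\delta .
$$
Let $\Lambda\ge8$ be an absolute constant, to be chosen below. For
$0<\eta\le1$, define
$$
\chi(z)=\begin{cases}1-(1+z/\Lambda)^{-\eta},&z\ge0,\\
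\eta z/\Lambda,&z\le0.\end{cases}
$$
This is a concave $C^1$ function with $\chi(0)=0$ and $\chi(\infty)=1$.
It satisfies
\begin{equation}\label{eq:chi}
0<\chi'\le\eta,\qquad z\chi'(z)\le\eta,\qquad
|\chi''|\le2\chi'/\Lambda .
\end{equation}
With $\theta=9/10$, set
$$
Z^\pm=\log p^\pm+\theta\log p^\mp,\qquad
\Psi^\pm(k,y)=p^\pm\chi(Z^\pm),\qquad
\phi(k)=\Psi^\pm(k,0).
$$
Since $Z^\pm=\frac1{10}\log p^\pm+2\theta\log k\ge\frac1{10}\log p^\pm$,
we have
\begin{equation}\label{eq:Psi}
-\eta\le\Psi^\pm\le p^\pm .
\end{equation}
For fixed $\eta$, the sum $\Psi^++\Psi^-$ is comparable to $p^0$ at
large momenta. As $\eta\to0$, it tends to zero pointwise.

\begin{lemma}\label{lem:povzner}
If $\Lambda$ is large enough, every $B$ satisfying \eqref{ass:B} obeys
$$
\av{B\Delta\Psi^\pm}\le C\eta\,\cW_1,\qquad
\av{B\Delta\phi}\le C\eta\,\cW_0 ,
$$
where $C$ depends only on $B_0$.
\end{lemma}

\begin{proof}
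By reflection, it suffices to treat $\Psi=\Psi^+$ in the first estimate.
Write $Z=Z^+$ and $\xi_\pm=(p^\pm-q^\pm)/P^\pm$.

\smallskip
\emph{Step 1 (the logarithmic moment).} We prove that
\begin{equation}\label{eq:key}
\av{B\Delta(p^+Z)}\le\av B\,P^+
\Bigl(\frac54\delta^2-\frac14\xi_+^2\Bigr).
\end{equation}
Let
$$
E(z)=\frac{(1+z)\log(1+z)+(1-z)\log(1-z)}2
=\sum_{i\ge1}\frac{z^{2i}}{2i(2i-1)} .
$$
Then $E'=\operatorname{artanh}$, and
$$
p^+Z(p)+q^+Z(q)
=P^+\Bigl(\log\frac{P^+}2+\theta\log\frac{P^-}2+F(\xi_+,\xi_-)\Bigr),
$$
where
$$
F(\xi_+,\xi_-)=E(\xi_+)
+\theta\bigl(E(\xi_-)+(\xi_+-\xi_-)E'(\xi_-)\bigr).
$$
Only $F$ changes in a collision. We have $E'(\xi_+)-E'(\xi_-)=\delta$,
and so $|\xi_+-\xi_-|\le|\delta|$. Convexity of $E$ gives
\begin{equation}\label{eq:pre}
F(\xi_+,\xi_-)\ge(1+\theta)E(\xi_+)-\delta^2
\ge\frac{1+\theta}2\xi_+^2-\delta^2 .
\end{equation}

The functionals $p\mapsto p^\pm$ are represented by null vectors
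$l_\pm$ with $l_+\cdot l_-=-2$. Write
$l_\pm=P^\pm(-P/s+n_\pm/\sqrt s)$, where $n_\pm$ are unit vectors in
$P^\perp$. With $b=g/\sqrt s$, we find
$$
\xi_\pm'=b\,n_\pm\cdot\omega,\qquad n_+\cdot n_-=1-\frac{2s}{K^2}.
$$
Each $\xi'_\pm$ is uniformly distributed on $[-b,b]$. The conditional
mean of $\xi_+'$ given $\xi_-'$ is $(n_+\cdot n_-)\xi_-'$. Consequently,
$$
\av{F(\xi_+',\xi_-')}_\omega=(1+\theta)\bar E-\frac{2\theta s}{K^2}A,
$$
where
$$
\bar E=\sum_{i\ge1}\frac{b^{2i}}{2i(4i^2-1)},\qquad
A=\sum_{i\ge1}\frac{b^{2i}}{4i^2-1}\le\frac{b^2}2 .
$$
Comparing the series gives
$\bar E\le\frac A2-\frac{b^4}{60}\le\frac A2(1-\frac{b^2}{15})$. Thus
$$
\av{F(\xi_+',\xi_-')}_\omega\le AU,\qquad
U=\frac{1+\theta}2\Bigl(1-\frac{b^2}{15}\Bigr)-\frac{2\theta s}{K^2}.
$$

Now average over $\varphi$. The quantities $K$, $P^+$ and $\xi_\pm$ do
not depend on it. From \eqref{eq:s},
$$
\frac{2\av s}{K^2}=1-\xi_+\xi_-+\frac4{K^2},\qquad
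\Bigl\langle\frac1s\Bigr\rangle=\frac1{2\sqrt{K^2+\cW_0}} .
$$
Put $z=2/K$. Since $b^2=1-4/s$, we get $\av{b^2}\ge1-z$. Inserting
$\theta=9/10$,
$$
\av U\le\theta\xi_+\xi_--\frac{4-19z+270z^2}{300}\le\theta\xi_+\xi_- .
$$
As functions of $s$, the product $BA$ is nondecreasing and $U$ is
decreasing. Chebyshev's integral inequality gives
$$
\av{BAU}\le\av{BA}\av U
\le\frac\theta2\av B\bigl(\xi_+^2+|\xi_+||\delta|\bigr).
$$
Subtract $\av B$ times \eqref{eq:pre}, and use
$2|\xi_+||\delta|\le\xi_+^2+\delta^2$. This proves \eqref{eq:key}.

\smallskip
\emph{Step 2 (the estimate for $\Psi$ when $|\delta|\le1$).} We may
assume that $u=\log(p^+/q^+)\ge0$. Put $Z_0=Z(p)$ and $Z_*=Z(q)$. Then
$\xi_+=\tanh(u/2)$ and $|Z_0-Z_*|\le2u+2|\delta|$. For the outgoing
particles, bound $\chi$ above by its tangent at $Z_0$. For $q$, use
Taylor's formula and \eqref{eq:chi}. This gives
$$
\Delta\Psi\le\chi'(Z_0)\Bigl(\Delta(p^+Z)
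+\frac{q^+}\Lambda|Z_0-Z_*|^2e^{2|Z_0-Z_*|/\Lambda}\Bigr).
$$
Since $q^+\le P^+e^{-u}$ and $\Lambda\ge8$, the last term in parentheses
is at most
$$
\frac C\Lambda P^+(u^2+\delta^2)e^{-u/2}
\le\frac{C'}\Lambda P^+(\xi_+^2+\delta^2),
$$
with absolute constants. Choose $\Lambda\ge4C'$. By \eqref{eq:key},
\begin{equation}\label{eq:near}
\av{B\Delta\Psi^\pm}\le C\eta\av BP^0\delta^2\qquad(|\delta|\le1).
\end{equation}
By \eqref{eq:s}, the right side is at most $C\eta\cW_1$.

\smallskip
\emph{Step 3 (the estimate for $\Psi$ when $|\delta|\ge1$).} Let
$a=\log(2P^0)>0$. Both outgoing particles have $Z\le2a$. By
\eqref{eq:chi},
$$
\chi(2a)-\chi(Z(p))\le\chi(2a)-\chi\Bigl(\frac{\log p^+}{10}\Bigr)
\le\eta\log20+\eta\log\frac{2P^0}{p^+}.
$$
Multiply by $p^+$ and add the corresponding inequality for $q$. We
obtain $\Delta\Psi\le C\eta P^0$. Together with \eqref{eq:s}, this
completes the first estimate.

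\smallskip
\emph{Step 4 (the estimate for $\phi$).} Assume $k\ge k_*$. Suppose
first that $|\delta|\ge1$. The function $\sqrt{p^+p^-}$ is
superadditive, so $k'+k_*'\le K$. Also, $\phi(k)/k$ is nonnegative and
increasing, and $\phi'(k)\le C\eta k$. Hence
$$
\Delta\phi\le\phi(K)-\phi(k)\le C\eta(K^2-k^2)
\le C\eta\,kk_*\cosh\delta ,
$$
and \eqref{eq:s} gives the result.

For $|\delta|\le1$, let $\Phi=(\Psi^++\Psi^-)/2$. This function is even
in $y$. With $z=(1+\theta)\log k$ and $\tilde\chi=\chi+\chi'/10$,
$$
\pa_y\Phi=\frac k2\Bigl(e^y\tilde\chi\bigl(z+\tfrac y{10}\bigr)
-e^{-y}\tilde\chi\bigl(z-\tfrac y{10}\bigr)\Bigr).
$$
The function $\tilde\chi$ is increasing, and it is positive on
$[0,\infty)$. Therefore $\Phi\ge\phi$ everywhere. The same formula shows
that $\Phi-\phi\le C\eta k^2y^2$ for $|y|\le1$. The desired inequality
is invariant under radial boosts, so we may take $y=0$. Then
$$
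\Delta\phi\le\Delta\Phi+C\eta k_*^2\delta^2,\qquad P^0\le Ck .
$$
Now \eqref{eq:near} gives
$\av{B\Delta\phi}\le C\eta\av Bkk_*\delta^2\le C\eta\cW_0$.
\end{proof}

\subsection{Interaction estimates}
We return to the approximate solutions. For a locally Lipschitz function
$\psi(t,r,k,\vt)$, the current
$J[\psi]=r^2\int(e^\lambda,e^\mu v)\psi f\,d\bp$ satisfies
\begin{equation}\label{eq:current}
\begin{gathered}
\Div_{t,r}J[\psi]=r^2e^\lambda\int\dot\psi f\,d\bp+\cC[\psi],\\
\cC[\psi]=\frac{r^2e^\sigma}2\int\av{\mathsf B_n\Delta\psi}\,d\mathfrak m .
\end{gathered}
\end{equation}
Passing from $y$ to $\vt$ is a boost. It commutes with the collision
kinematics and preserves $k$, $\delta$ and $K$. By \eqref{eq:bounded},
it changes energies by a bounded factor away from the centre. Hence
Lemma \ref{lem:povzner} applies there to $\Psi^\pm(k,\vt)$.

\begin{lemma}\label{lem:bony}
For every compact interval $I\subset(0,\infty)$ and all large $n$,
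$$
\int_0^T\!\!\int_I\int(\cW_0+\cW_1)\,d\mathfrak m\,dr\,dt\le C_I .
$$
\end{lemma}

\begin{proof}
For a Lipschitz field $X=(X^0,X^1)$ on $[0,T]\times\R$ with compact
support, put $\|X\|=\sup_t\|X^0(t)\|_{L^1}+\|\Div X\|_{L^1}$.
Differentiating the Bony functional
$\iint_{\bar r<r}X^0(t,\bar r)Y^0(t,r)\,d\bar r\,dr$ gives
\begin{equation}\label{eq:wedge}
\Bigl|\iint(X^0Y^1-X^1Y^0)\,dr\,dt\Bigr|\le2\|X\|\,\|Y\| .
\end{equation}
We apply this to $X=\zeta J[\psi_1]$ and $Y=\zeta J[\psi_2]$, where
$0\le\zeta\in C_c^\infty(0,\infty)$ is arbitrary. Since
$v(p)-v(q)=kk_*\sinh\delta/(p^0q^0)$, the integrand equals
\begin{equation}\label{eq:wedge2}
\frac{\zeta^2r^4e^\sigma}2\int kk_*\sinh\delta\,
\bigl(\psi_2(p)\psi_1(q)-\psi_1(p)\psi_2(q)\bigr)\,d\mathfrak m .
\end{equation}
All functions $\psi(k,\vt)$ used below satisfy
$|\psi|+|\dot\psi|\le Cp^0$ on the support of $\zeta$, by
\eqref{eq:char} and \eqref{eq:bounded}. Hence
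$\|\zeta J[\psi]\|\le C+\|\zeta\,\cC[\psi]\|_{L^1}$.

\smallskip
\emph{Step 1.} Take the collision invariants $\psi_1=k\cosh\vt$ and
$\psi_2=k\sinh\vt$. The integrand in \eqref{eq:wedge2} is then $\cW_0$.
This proves the bound for $\cW_0$.

\smallskip
\emph{Step 2.} Write $\Delta k=N-N'$, where $N=K-k-k_*\ge0$ and
$N'=K-k'-k_*'\ge0$. We have $N\le kk_*(\cosh\delta-1)$. By \eqref{eq:s},
$\mathsf B_nN\le4B_0\cW_0$. Testing \eqref{eq:current} for $\psi=k$ with
$\zeta$ gives $|\iint\zeta\,\cC[k]\,dr\,dt|\le C$. With Step 1, we
conclude that
\begin{equation}\label{eq:post}
\iint\zeta\int\av{\mathsf B_n(N+N')}\,d\mathfrak m\,dr\,dt\le C .
\end{equation}

\smallskip
\emph{Step 3.} Keep $\psi_1$, and take $\psi_2=k\cosh\vt\,\gd\vt$, where
$\gd\vt=\int_0^\vt dz/\cosh z$. A function $kH(\vt)$ is homogeneous of
degree one in $(ke^\vt,ke^{-\vt})$. Its mixed derivative in these
variables is $(H-H'')/(4k)$, so it is concave if $H\ge H''$. For
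$H=\cosh\vt\,\gd\vt$ we have $H''-H=\tanh\vt$. Thus both functions
$k\pm\psi_2$ are concave, and hence superadditive. It follows that
$$
|\Delta\psi_2|\le N+N' .
$$
By \eqref{eq:post}, $\|\zeta J[\psi_2]\|\le C$. The integrand in
\eqref{eq:wedge2} is now
$$
k^2k_*^2\sinh\delta\,\cosh\vt\cosh\vt_*\,(\gd\vt-\gd\vt_*)\ge0.
$$
Integrate $1/\cosh$ over an interval of length $\min\{1,|\delta|\}$ next
to either endpoint. This gives
$$
\cosh\vt\cosh\vt_*\,|\gd\vt-\gd\vt_*|
\ge e^{-1}|\tanh\delta|\max\{\cosh\vt,\cosh\vt_*\}.
$$
So the integrand dominates $\cW_1/C$, and \eqref{eq:wedge} completes the
proof.
\end{proof}

\subsection{Tightness of the energy}
Let $0\le W(t,r)\le1$ be supported in $[0,T]\times I$. Lemmas
\ref{lem:povzner} and \ref{lem:bony} give
\begin{equation}\label{eq:small}
\iint W\,\cC[\psi]\,dr\,dt\le C_I\,\eta
\qquad\text{for }\psi=\phi(k)\text{ or }\psi=\Psi^\pm(k,\vt).
\end{equation}
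The constant deteriorates as $I$ approaches the centre. We shall
therefore choose weights for which the flux from the centre is bounded
by \eqref{eq:flux}, with a constant independent of $h$.

\begin{theorem}\label{thm:tail}
For every compact interval $I\subset(0,\infty)$,
$$
\lim_{R\to\infty}\ \sup_n\ \sup_{t\le T}
\int_{r\in I,\ p^0>R}p^0f_n(t)=0 .
$$
\end{theorem}

\begin{proof}
Each $f_n$ has compact support for $t\le T$. We may thus replace
$\sup_n$ by $\limsup_n$.

\smallskip
\emph{Step 1 (transverse momentum).} We first prove, for every $I$, that
\begin{equation}\label{eq:ktail}
\tau_I(R):=\limsup_n\ \sup_{t\le T}\int_{r\in I,\ k>R}kf_n(t)
\longrightarrow0\qquad(R\to\infty).
\end{equation}
The function $r\phi(k)$ is nearly conserved, because the angular
momentum is conserved. Indeed, \eqref{eq:char} and \eqref{eq:chi} give
$$
\Bigl|\frac d{dt}(r\phi)\Bigr|
=\bigl|cv\,(\phi-k\phi'+\phi'/k)\bigr|\le C\eta k .
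$$
Let $\bar\zeta$ be a smooth nonincreasing function that equals one on
$[0,\max I+T]$ and vanishes for large arguments. Take $h<\min\{1,\min I\}$,
and use $\psi=\zeta_h(r)\bar\zeta(r+t)\,r\phi(k)$ in \eqref{eq:current}.
The derivative of $\bar\zeta$ makes a nonpositive contribution. By
\eqref{eq:flux} and \eqref{eq:small},
$$
\int e^\lambda\psi f\,(t)\le\int e^\lambda\psi f\,(0)
+C_h\eta+\frac{Th}{|\log h|}.
$$
Let $n\to\infty$ and then $\eta\to0$. The initial term tends to zero by
dominated convergence. For each fixed $\eta$, we have $\phi(k)\ge k/2$
when $k$ is large. Letting $h\to0$ proves \eqref{eq:ktail}.

\smallskip
\emph{Step 2 (weights transported along light rays).} Fix $t_1\le T$ and
a cutoff $0\le\zeta\in C_c^\infty(0,\infty)$ equal to one on $I$. For
$t\le t_1$ and $r>r_n$, define $W_\pm\ge0$ by
$$
(\pa_t\pm c\,\pa_r)W_\pm=\mp\kappa W_\pm,\qquad W_\pm(t_1,r)=\zeta(r).
$$
The rays $dr/dt=\pm c$ do not reach $r_n$ in finite time, since
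$c\le1-r_n/r$. Take $h<1$ below the support of $\zeta$. Then $W_-=0$ for
$r\le h$. Both functions $\zeta_hW_\pm$ are supported in a compact
interval $I_h\subset(0,\infty)$ that does not depend on $n$ or $t_1$. We
claim that
\begin{gather}
W_\pm+|\pa_rW_\pm|\le C_h\qquad\text{for }r\ge h^2,\label{eq:W1}\\
W_+\le C_\zeta\,e^{-\lambda-\Theta}\qquad\text{for }r>r_n,\label{eq:W2}
\end{gather}
where $C_\zeta$ is independent of $h$.

Since $k^2/p^0\le2\min\{p^+,p^-\}$, we have $\rho-S\le2(\rho\mp j)$. On
the other hand,
$$
(\pa_t\pm c\,\pa_r)m=\pm4\pi r^2c\,(\rho\mp j).
$$
The mass is bounded. Hence the integral of $\rho-S$ along any ray
segment in $[0,T]\times I_h$ is at most $C_h$. By \eqref{eq:coef} and
the definition of $\cR$, we have
$|\pa_rc|+|\pa_r\kappa|\le C_h(1+\rho-S)$ there. Differentiating the
equation for $W_\pm$ in $r$ and applying Gronwall's lemma along rays
gives \eqref{eq:W1}.

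Next, \eqref{eq:E1}, \eqref{eq:coef} and \eqref{eq:frame} give
$$
(\pa_t+c\,\pa_r)(\lambda+\Theta)
=\kappa+4\pi re^\sigma(\rho+S-2j)\ge\kappa .
$$
Therefore $W_+e^{\lambda+\Theta}$ is nondecreasing along outgoing rays.
Its values at time $t_1$ are bounded by \eqref{eq:bounded}. This proves
\eqref{eq:W2}.

\smallskip
\emph{Step 3 (radial momentum).} Put $\tilde p^\pm=ke^{\pm\vt}$. By
\eqref{eq:char},
$$
\frac d{dt}(W_\pm\tilde p^\pm)
=\pm c\,(1\mp v)\,\tilde p^\pm
\Bigl(\frac{1-k^{-2}}rW_\pm-\pa_rW_\pm\Bigr).
$$
Since $(1\mp v)p^\pm=k^2/p^0\le k$, the right side is at most $C_hk$ in
absolute value for $r\ge h^2$. Evaluate $Z^\pm$ and $\Psi^\pm$ at
$(k,\vt)$. Then $|\dot Z^\pm|\le C_h$. For $R\ge1$, \eqref{eq:chi} gives
$$
k|\chi(Z^\pm)|\le k\mathbf 1_{k>R}+C_h\eta Rp^0 .
$$
Consequently,
$$
\Bigl|\frac d{dt}(W_\pm\Psi^\pm)\Bigr|
\le C_h\bigl(k\mathbf 1_{k>R}+\eta Rp^0\bigr).
$$

Use $\psi=\zeta_h(W_+\Psi^++W_-\Psi^-)$ in \eqref{eq:current}, and
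integrate over $[0,t_1]$. Only $W_+$ meets the support of $\zeta_h'$.
There, \eqref{eq:Psi}, \eqref{eq:W1} and \eqref{eq:W2} give
$W_+|\Psi^+|\le2C_\zeta p^0+C_h\eta$. By \eqref{eq:flux} and
\eqref{eq:small},
\begin{multline*}
\int e^\lambda\zeta(\Psi^++\Psi^-)f\,(t_1)
\le\int e^\lambda\psi f\,(0)+C_h\eta R\\
+C_h\sup_{t\le T}\int_{r\in I_h,\ k>R}kf(t)+\frac{2C_\zeta T}{|\log h|}.
\end{multline*}
We have $|\psi|\le C_hp^0\min\{1,\eta p^0\}$. So the initial term tends
to zero, uniformly in $t_1$, as $n\to\infty$ and then $\eta\to0$. Hence
$$
\limsup_{\eta\to0}\ \limsup_n\ \sup_{t\le T}
\int e^\lambda\zeta(\Psi^++\Psi^-)f_n(t)
\le C_h\tau_{I_h}(R)+\frac{2C_\zeta T}{|\log h|}.
$$
Let $R\to\infty$, using \eqref{eq:ktail}, and then let $h\to0$. The left
side is therefore at most zero.

Finally, for each $\eta$ there is $R_\eta$ such that, on the support of
$\zeta$,
$$
\Psi^++\Psi^-\ge C_\zeta^{-1}p^0\mathbf 1_{p^0>R_\eta}-2\eta ,
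$$
after enlarging $C_\zeta$ if necessary. The particle number is bounded,
so the theorem follows.
\end{proof}

\appendix
\section{The approximate system and the chain rule}

This appendix proves the two auxiliary results used in Section
\ref{sec:main}. In the first one, $n$ is fixed and constants may depend
on it.

\begin{lemma}\label{lem:approx}
The system \eqref{eq:B}--\eqref{eq:E2}, with collision operator $Q_n$
and data $f_0^n$ and \eqref{eq:m0}, has a solution for $t\ge0$, $r>r_n$.
On bounded time intervals, $f\ge0$ is Lipschitz and compactly supported
in $\{r>r_n\}$. Moreover, $m=r_n/2$ near $r_n$, and $\sigma=0$ for large
$r$.
\end{lemma}

\begin{proof}
\emph{Step 1 (the collision operator).} Identify $P^\perp$ with $\R^3$
by the standard boost. Then $p'$, $q'$ and $g$ are locally Lipschitz in
$(\bp,\bq)$, uniformly in $\omega$. On bounded sets of functions with a
common compact support, $Q_n^+$ and $L_n$ are therefore Lipschitz in the
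uniform norm. They also satisfy
$$
\operatorname{Lip}Q_n^+(f)+\operatorname{Lip}L_n(f)
\le C(1+\operatorname{Lip}f).
$$

We need in addition the linear bound
\begin{equation}\label{eq:Linf}
\|Q_n^+(f)\|_\infty\le C_n\|f\|_\infty .
\end{equation}
To prove it, test $Q_n^+(f)$ against $\psi\ge0$ and exchange primed and
unprimed variables. Let $\alpha$ be the angle between $\omega$ and
$p-q$. By symmetry in $p$ and $q$, we may restrict to $\alpha\le\pi/2$ at
the cost of a factor two. Bound $f(p)$ by $\|f\|_\infty$. In the rest
frame of $q$ we have $d\bp/p^0=\frac12g^2\sqrt{g^2+4}\,dg\,d\Omega$, and
the relative momentum of $p'$ and $q$ is $g\cos(\alpha/2)$. For fixed
$\alpha$, the image of this measure under $p\mapsto p'$, averaged over
the remaining angle, is rotation invariant. Its density with respect to
$d\bp'/p'^0$ is thus at most $\cos^{-4}(\alpha/2)\le4$. We obtain
$$
\int\psi\,Q_n^+(f)\,d\bp
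\le\frac{8B(n)\,\nu}{1+\nu/n}\,\|f\|_\infty\|\psi\|_{L^1},
$$
which is \eqref{eq:Linf}.

\smallskip
\emph{Step 2 (local existence).} Take as unknown the function
$F(t,r,\vt,\ell)$ that represents $f$ in the boosted variables. Given
$F(t)$, the moments at radius $r$ are smooth functions of the number
$\Theta(t,r)$. Equations \eqref{eq:E1}, together with
$$
\pa_r\Theta=-4\pi re^{2\lambda}j,\qquad\pa_r\kappa=-\cR,
$$
form a system of ordinary differential equations for
$(m,\sigma,\Theta,\kappa)$. We integrate it inward from the exterior
values $(M_n,0,0,-M_n/r^2)$, where $M_n=m_n(0,\infty)$.

The datum $f_0^n$ determines $F(0)$, and a solution of this system with
$0<2m<r$ on a compact interval containing the radial support in its
interior. Suppose $F(t)$ is uniformly close to $F(0)$, with support in a
fixed compact set. Then the system is solvable on the same interval. Its
solution is Lipschitz in $r$, and it depends on $F(t)$ in a Lipschitz
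way in the uniform norm. It remains to solve
\begin{equation}\label{eq:F}
\pa_tF+c\tanh(\vt-\Theta)\,\pa_rF
+\Bigl(\kappa+\frac cr(1-k^{-2})\Bigr)\pa_\vt F
+e^\mu L_nF=e^\mu Q_n^+ .
\end{equation}
Iterate, computing the coefficients, $L_n$ and $Q_n^+$ from the previous
iterate. Radial supports grow at speed at most one, and $Q_n^+$ is
supported in $\{p^0\le n\}$. By Step 1 and the method of
characteristics, for a short time the iteration preserves a ball of
nonnegative Lipschitz functions and contracts in the uniform norm. This
gives a local solution.

\smallskip
\emph{Step 3 (the remaining field equations).} Put
$$
a=\pa_tm+4\pi r^2cj,\qquad\gamma=\pa_t\Theta-\kappa-c\,\pa_r\mu .
$$
In the original variables, \eqref{eq:F} reads
$$
\pa_tf+c\frac\bp{p^0}\cdot\nabla_\bx f
-(a_1w+a_2p^0)\frac\bx r\cdot\nabla_\bp f=e^\mu Q_n(f),
$$
with $a_1=-4\pi re^\sigma j$ and $a_2=c\,\pa_r\mu+\gamma$. Its energy and
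momentum moments are
\begin{align*}
\pa_t\rho+cr^{-2}\pa_r(r^2j)+a_1(\rho+S)+2a_2j&=0,\\
\pa_tj+cr^{-2}\pa_r(r^2S)-cr^{-1}S_\perp+2a_1j+a_2(\rho+S)&=0 .
\end{align*}
Differentiate $a$ and $\gamma$ in $r$, and insert these identities and
\eqref{eq:E1}. For almost every $t$, the result is
$$
\pa_ra=-8\pi r^2j\,\gamma,\qquad
\pa_r\gamma=\gamma\,\pa_r\sigma-8\pi e^{4\lambda}j\,a .
$$
Both functions vanish for large $r$, so they vanish identically. Hence
\eqref{eq:E2} and \eqref{eq:B} hold. In particular, $m=r_n/2$ inside the
inner edge of the matter, and we extend the metric to $r>r_n$ as a
vacuum solution.

\smallskip
\emph{Step 4 (continuation).} Suppose the maximal time of existence is
finite. The first paragraph of the proof of Lemma \ref{lem:apriori}
applies up to that time. The radial support therefore stays in a compact
subset of $(r_n,\infty)$, near which $\lambda$ is bounded. Then $\mu$,
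$\Theta$ and $\kappa$ are bounded there as well. By \eqref{eq:char} and
the support property of $Q_n^+$, the momentum support stays bounded. By
\eqref{eq:Linf}, so does $\|f\|_\infty$. Thus the coefficients of the
transport field in \eqref{eq:F} are uniformly Lipschitz in
$(r,\vt,\ell)$. Step 1 and Gronwall's lemma bound $\operatorname{Lip}F$.
The solution can then be continued by Step 2, a contradiction.
\end{proof}

The second lemma reduces to the known chain rule for nearly
incompressible Sobolev fields; see \cite{DeL,DL2}.

\begin{lemma}\label{lem:chain}
Let $\cT$ be the operator associated with the limit metric of Lemma
\ref{lem:compact}. Let $u\ge0$ be bounded and spherically symmetric.
Suppose that $\cT u=G\in L^1_\loc$ on $[0,\infty)\times\{\bx\ne0\}$, with
initial datum $u_0$. Then, for every $\beta\in C^1([0,\infty))$, we have
$\cT\beta(u)=\beta'(u)G$ there, with initial datum $\beta(u_0)$.
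\end{lemma}

\begin{proof}
On symmetric functions, $d\bx\,d\bp=8\pi^2\ell\,p^0\,dr\,dy\,d\ell$. The
variable $\ell$ is only a parameter in the equation. The function
$\Theta$ is continuous and belongs to $W^{1,1}_\loc$ in $(t,r)$. By
mollifying $\Theta$, we see that test functions of the form
$\psi(t,r,y+\Theta,\ell)$ are admissible. The change of variables
$\vt=y+\Theta$ preserves Lebesgue measure. By \eqref{eq:frame}, the
equation is therefore equivalent to
$$
\pa_t(\varrho u)+\Div_{r,\vt}(\mathbf b\,\varrho u)=p^0G,
\qquad\varrho=e^\lambda p^0,
$$
where $\mathbf b=(\dot r,\dot\vt)$ is given by \eqref{eq:char}. Since
$\cT1=0$, we also have $\pa_t\varrho+\Div(\mathbf b\varrho)=0$.

The $r$-derivatives of $c$, $\Theta$ and $\kappa$ are locally bounded by
$C(1+\rho)$. Hence $\mathbf b$ belongs to $W^{1,1}_\loc$ in $(r,\vt)$,
locally uniformly in $t$. For such a field and any locally bounded $z$,
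the commutator lemma \cite[Lemma II.1]{DL2} states that
$$
\Div(\mathbf bz_\eps)-(\Div(\mathbf bz))_\eps\to0
\quad\text{in }L^1_\loc,
$$
where the subscript denotes mollification in $(r,\vt)$. Apply this to
$z=\varrho$ and to $z=\varrho u$. Then differentiate
$\varrho_\eps\beta((\varrho u)_\eps/\varrho_\eps)$. This expression is
homogeneous of degree one in $(\varrho_\eps,(\varrho u)_\eps)$, so the
terms containing $\Div\mathbf b$ cancel. Let $\eps\to0$ and return to the
variable $y$.
\end{proof}

\end{document}
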